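# A recognition principle for equivariant iterated loop spaces over compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a finite group $G$, the $V$-fold loop $G$-spaces are the grouplike algebras over the little $V$-disks operad. For compact Lie groups this is false. We replace little disks by little tubes around orbits and prove a recognition principle for every compact Lie group and every representation. We deduce one for connective genuine $G$-spectra. For finite groups our algebras are exactly the $E_V$-algebras.

## 1. Introduction

Let $G$ be a compact Lie group and $V$ a finite-dimensional orthogonal representation. Subgroups are closed. A based space is *$n$-connective* if it is $(n-1)$-connected. A based $G$-space $X$ is *$V$-connective* if $X^H$ is $(\dim V^H)$-connective for all $H$.

### Known results

For finite $G$, Guillou and May [GM, §§1.3, 2.3] proved that an $E_V$-algebra is a $V$-fold loop space if it is $G$-connected, or if it is grouplike and $V^G\neq0$. They also proved the stable version. Their work builds on Hauschild, Costenoble–Waner and Rourke–Sanderson.

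The best previous result is due to Juran [Ju, Theorem A]. For **finite** $G$ and arbitrary $V$, grouplike $E_V$-algebras are equivalent to $V$-connective based $G$-spaces. The recent machine of Kong, May and Zou [KMZ] is also for finite groups.

For groups of positive dimension, the following is known.

- Segal showed that the approximation theorem fails for the circle. Blumberg [Bl] analysed the failure of equivariant $\Gamma$-spaces.
- Caruso and Waner [CW] modelled the single space $(\Omega^V\Sigma^VX)^G$ by configurations of orbits, for large $V$.
- Blumberg [Bl] characterized the continuous functors $Z$ on finite based $G$-complexes that give $\Omega$-$G$-spectra. That input already contains the deloopings $Z(S^V)$.

To my knowledge, no recognition principle for $V$-fold loop spaces over general compact Lie groups was known, even for the circle.

### New results

A *tube* for $H\subset G$ is a $V$-framed $H$-manifold of the form $H\times_KW$. In §2 we define the $\infty$-category $\mathrm{Alg}_V$ of *little $V$-tubes algebras*. Such an algebra is a $G$-space with operations indexed by embeddings of tubes, compatible with restriction to subgroups. Tubes around orbits of positive dimension give the dimension-shifting transfers.

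Write $(\mathcal S^G_*)_{\ge V}$ for the $\infty$-category of $V$-connective based $G$-spaces.

**Theorem A.** *For every compact Lie group $G$ and every $V$ there is an adjunction*
$$\mathsf B:\mathrm{Alg}_V\rightleftarrows(\mathcal S^G_*)_{\ge V}:\Gamma,$$
*where $\Gamma X$ has underlying $G$-space $\Omega^VX$. The counit is an equivalence. The unit $A\to\Gamma\mathsf BA$ is an equivalence if and only if $A$ is grouplike. Consequently:*

1. *Grouplike algebras are equivalent to $V$-connective based $G$-spaces, and the unit is the initial map from $A$ to a grouplike algebra.*
2. *A based $G$-space is a $V$-fold loop space if and only if it underlies a grouplike algebra.*
3. *The free grouplike algebra on a based $G$-space $Y$ has underlying $G$-space $\Omega^V\Sigma^VY$.*

**Theorem B.** *For every compact Lie group $G$ and every $G$-universe $U$, connective $G$-spectra indexed on $U$ are equivalent to grouplike little $U$-tubes algebras (defined in §6). The suspension spectrum of $Y$ corresponds to the free grouplike algebra on $Y$.*

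The next theorem shows that Theorem A extends the finite case, and that ordinary operads cannot do the same job.

**Theorem C.**

1. *For finite $G$, $\mathrm{Alg}_V$ is equivalent to the $\infty$-category of $E_V$-algebras in $G$-spaces.*
2. *Suppose the identity component of $G$ acts nontrivially on $V$. Then there is a $G$-connected finite based $G$-complex $X$ such that $\mathbf CX\not\simeq\Omega^V\Sigma^VX$ for the monad $\mathbf C$ of every reduced operad of $G$-spaces.*

Group completion in Theorem A is meant in the universal sense of [Ju]. For non-grouplike $A$ we do not claim a homological group completion on each fixed point space.

The proof adds one orbit type at a time and reduces to the nonequivariant theorem of May and Segal. It does not use the finite group case. Resolving by free algebras is May's idea [Ma]. Applying nonabelian Poincaré duality to a punctured representation is Juran's [Ju].

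### Conventions and quoted results

Let $\mathcal S$ be the $\infty$-category of spaces and $\mathcal O_G$ the topological orbit category. By Elmendorf's theorem, $\mathcal S^G_*=\mathrm{Fun}(\mathcal O_G^{op},\mathcal S_*)$. Topological categories are regarded as $\infty$-categories, and limits, colimits and Kan extensions are homotopical. We use the following results.

**(F1)** [Il] A compact smooth $H$-manifold is a finite $H$-CW complex with its boundary as a subcomplex.

**(F2)** [Wa, §4] It can be built from $\emptyset$ by attaching finitely many handles $H\times_K(D(W_1)\times D(W_2))$ along $H\times_K(S(W_1)\times D(W_2))$, where the $W_i$ are $K$-representations.

**(F3)** [Ma], [Se] Let $C_nS$ be the free algebra over the little cubes operad $E_n$ on a space $S$. For $n\ge1$, the map $\alpha:C_nS\to\Omega^n\Sigma^nS_+$ induces an equivalence on classifying spaces of the underlying $E_1$-algebras. For $n=0$, $\alpha$ is the identity of $S_+$. The functor $\Omega^n$ preserves geometric realizations of $n$-connective based spaces.

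**(F4)** [HA, §4.7.3] Suppose a conservative right adjoint has a source with geometric realizations and preserves them. Then every object of the source is a geometric realization of free objects.

## 2. Little tubes algebras

### The category of framed manifolds

A *framed $H$-manifold* is the interior $M$ of a compact smooth $H$-manifold with boundary, together with an $H$-equivariant isomorphism $TM\cong M\times V$.

For two such manifolds, possibly for different subgroups, let $\mathcal E(M,N)$ be the space of triples $(g,e,\lambda)$, where:

- $g\in G$;
- $e:M_0\to N$ is a smooth embedding, not assumed equivariant, of a union $M_0$ of components of $M$;
- $\lambda_t:M_0\to GL(V)$, $0\le t\le1$, is a homotopy from the derivative $de$ to the constant map $g$.

Use the weak $C^\infty$ topology for $e$ and the compact-open topology for $\lambda$. Paths are composed pointwise, as in Steiner's operads:
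$$(g',e',\lambda')\circ(g,e,\lambda)=\big(g'g,\ e'e,\ (\lambda'_t\circ e)\cdot\lambda_t\big).$$
This is strictly associative and unital. If $M$ is a framed $H$-manifold, each $h\in H$ defines an automorphism $\hat h=(h,h,h)$ of $M$.

Let $\mathcal M_G$ be the topological category of pairs $(H,M)$, with $M$ a framed $H$-manifold, and morphism spaces
$$\mathcal M_G\big((H,M),(K,N)\big)=\big(\mathcal E(M,N)/H\big)^K.$$
Here $H$ acts by precomposition and $K$ by postcomposition. A morphism thus restricts to a subconjugate group, discards some components, and embeds the rest equivariantly. For $H\subset G$ there is an evident functor $\mathcal M_H\to\mathcal M_G$.

Let $\mathrm{Man}^H\subset\mathcal M_H$ be the full subcategory on the objects $(H,M)$. Its morphisms are the triples $(1,e,\lambda)$ with $e$ and $\lambda$ equivariant. Let $\mathrm{Emb}^H(M,N)$ be the space of *total* morphisms, those with $M_0=M$. An equivariant isotopy $s_\tau$ starting at the identity lifts to a path in $\mathrm{Emb}^H(M,M)$, by $\lambda_t=ds_{(1-t)\tau}$.

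A *tube* is a framed $H$-manifold diffeomorphic to $H\times_KW$, for an orthogonal $K$-representation $W$. We fix such a diffeomorphism and call $H/K$ the *core*. If $K\neq H$, the tube has no $H$-fixed point. If $K=H$, it is isomorphic to $V$: the framing at the origin identifies $W$ with $V$, and radial contraction supplies $\lambda$.

Let $\mathcal T^H\subset\mathrm{Man}^H$ be the full subcategory of *tube systems*, that is, finite disjoint unions of tubes. It is the category of operators of a coloured operad whose colours are the tubes. For $T:\mathcal T^H\to\mathcal S$, put
$$\int_MT=\operatorname*{colim}_{D\to M}T(D)=\mathrm{Emb}^H(-,M)\otimes T.$$
The colimit and the coend are taken over tube systems and total morphisms.

Call a functor $T$ on $\mathcal T^H$ or $\mathrm{Man}^H$ *multiplicative* if $T(\emptyset)\simeq *$ and the projections give $T(M\sqcup N)\simeq T(M)\times T(N)$.

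Suppose $V=\mathbb R^n\oplus V'$ as an $H$-representation. A little cube $e$ is framed by $\lambda_t=(de)^{1-t}$, compatibly with composition. Identify $\mathbb R^n$ with the open cube by a framed diffeomorphism. Then, for multiplicative $T$, the space $T(\mathbb R^n\times P)$ is an $E_n$-algebra, naturally in $T$ and in the $V'$-framed manifold $P$.

### The definition

For $A:\mathcal M_G\to\mathcal S$, write $A^H(M)=A(H,M)$. For a framed $H$-manifold $M$, the morphisms $[\hat h]$ make $H/J\mapsto A^J(M)$ an $H$-space, which we denote $A(M)$.

**Definition 2.1.** A *little $V$-tubes algebra* is a functor $A:\mathcal M_G\to\mathcal S$ satisfying the following for every $H\subset G$.

- **(A1) Products.** The functor $A^H$ on $\mathrm{Man}^H$ is multiplicative.
- **(A2) Locality.** The map $\int_MA^H\to A^H(M)$ is an equivalence for every $M$.
- **(A3) Isotropy descent.** For every tube $D$ without $H$-fixed points, the map
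$$A^H(D)\longrightarrow\lim_{H/J\in\mathcal O_H^{op},\ J\ne H}A^J(D)$$
is an equivalence.

The *underlying $G$-space* is $A(V)$, based by $\emptyset\to V$. The algebra is *grouplike* if $\pi_0A^H(V)$ is a group whenever $V^H\ne0$.

The target in (A3) is $\mathrm{Map}^H(E\mathcal P,A(D))$, where $\mathcal P$ is the family of proper subgroups of $H$.

At each subgroup $H$, the only new space is $A^H(V)$. Axiom (A3) determines the values on the other tubes from smaller subgroups, and (A1) and (A2) determine the rest. By induction on $H$, a map of algebras is therefore an equivalence if it is one on underlying $G$-spaces.

### Loop spaces

Let $M^+$ be the one-point compactification. By (F1) it is a finite based $H$-complex. Put $c(H,M)=G_+\wedge_HM^+$. A morphism $[g,e,\lambda]$ induces the collapse map
$$G_+\wedge_KN^+\to G_+\wedge_HM^+,\qquad[a,y]\mapsto[ag,e^{-1}y],$$
where points outside the image of $e$ go to the basepoint. This defines $c:\mathcal M_G^{op}\to\mathcal S^G_*$. Put
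$$(\Gamma X)^H(M)=\mathrm{Map}^G_*(c(H,M),X)=\mathrm{Map}^H_*(M^+,X).$$
The functor $\Gamma:\mathcal S^G_*\to\mathrm{Fun}(\mathcal M_G,\mathcal S)$ has a left adjoint $\mathsf B$. It sends the functor corepresented by $(H,M)$ to $c(H,M)$.

The $H$-space $(\Gamma X)(M)$ is $\mathrm{Map}_*(M^+,X)$, so $(\Gamma X)(V)=\Omega^VX$. Every $\Gamma X$ satisfies (A1) and is grouplike. It satisfies (A3) because $E\mathcal P_+\wedge D^+\to D^+$ is an equivalence when $D^H=\emptyset$. We prove (A2) for $V$-connective $X$ in §4.

**Example.** Let $G=S^1$ and $V=\mathbb C\oplus\mathbb R^n$. Then $D=(\mathbb C\setminus0)\times\mathbb R^n$ is a tube around a free orbit. By (A3), $A^G(D)$ is determined by the structure at finite subgroups. The inclusion $D\subset V$ gives an operation $A^G(D)\to A^G(V)$. For $A=\Gamma X$ it is the dimension-shifting transfer $\Omega^{n+1}X\to(\Omega^VX)^G$.

## 3. Preliminary lemmas

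**Lemma 3.1.** *Let $D=D_1\sqcup\dots\sqcup D_k$ be a tube system and $O\subset M$ an invariant open set. Let $E(O)\subset\prod_i\mathrm{Emb}^H(D_i,M)$ be the open set of tuples sending the cores to distinct orbits in $O$. Then $\mathrm{Emb}^H(D,O)\to E(O)$ is an equivalence.*

*Moreover, if $kV$ denotes $k$ disjoint copies of $V$, evaluation at the origins is an equivalence $\mathrm{Emb}^H(kV,V)\to\mathrm{Conf}_k(V^H)$.*

*Proof.* The isotopy $s_\tau[h,w]=[h,w/\sqrt{1+\tau|w|^2}]$, $\tau\ge0$, shrinks a tube towards its core. Precomposition with it preserves both spaces. For large $\tau$ it carries any given compact subset of $E(O)$ into $\mathrm{Emb}^H(D,O)$. This proves the first claim.

For $D=kV$ and $O=M=V$, translation identifies $E(O)$ with $\mathrm{Conf}_k(V^H)\times E_0^k$, where $E_0$ is the space of framed embeddings fixing $0$. This $E_0$ is the homotopy fibre of the derivative map from the origin-preserving equivariant embeddings $V\to V$ to $\mathrm{Map}^H(V,GL(V))$. By rescaling, both of these spaces are compatibly equivalent to $GL(V)^H$. So $E_0$ is contractible. ∎

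**Lemma 3.2.** *The left Kan extension of $T:\mathcal T^H\to\mathcal S$ to $\mathrm{Man}^H$ is $M\mapsto\int_MT$. It is multiplicative if $T$ is.*

*Proof.* In the comma category of all morphisms $D\to M$, the total ones form a reflective subcategory. The reflection discards the components on which the morphism is undefined. This subcategory is therefore cofinal.

For $M\sqcup N$, the subcategory is the product of those for $M$ and $N$. For $\emptyset$, it is a point. Products in $\mathcal S$ preserve colimits in each variable, so the second claim follows. ∎

**Lemma 3.3.** *Let $W$ be the interior of a compact smooth $H$-manifold. If $X^K$ is $(\dim W^K+1)$-connective whenever $W^K\neq\emptyset$, then $\mathrm{Map}^H_*(W^+,X)$ is connected.*

*Proof.* A cell $H/K\times D^j$ of $W^+$, other than the basepoint, has $j\le\dim W^K$. So $\pi_jX^K=0$, and a nullhomotopy of any map can be built cell by cell. ∎

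**Lemma 3.4.** *Let $\mathcal J_0\subset\mathcal J$ be a full subcategory receiving no morphisms from objects outside it. Let $\Phi$ be a functor from $\mathcal J$ to $\mathcal S$ or $\mathcal S_*$. Restriction from functors over $\Phi$ to functors over $\Phi|_{\mathcal J_0}$ has a fully faithful right adjoint. Its image consists of the maps to $\Phi$ that are equivalences outside $\mathcal J_0$.*

*Proof.* Right Kan extension $r$ from $\mathcal J_0$ extends a functor by a point. The right adjoint is $T\mapsto rT\times_{r(\Phi|_{\mathcal J_0})}\Phi$. It agrees with $T$ on $\mathcal J_0$ and with $\Phi$ elsewhere. ∎

We apply this to $\mathrm{Man}^G\subset\mathcal M_G$ and to $\{G/G\}\subset\mathcal O_G^{op}$.

The functor $\Gamma$ evidently commutes with restriction to subgroups. So does its left adjoint.

**Lemma 3.5.** *For $H\subset G$ and any $A:\mathcal M_G\to\mathcal S$, the canonical map $\mathsf B(A|_{\mathcal M_H})\to\mathrm{res}^G_H\mathsf BA$ is an equivalence. Hence restriction preserves the unit and the counit.*

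*Proof.* We first check that the projection
$$\mathcal M_G((K,M),(J,N))\to(G/K)^J$$
is a Serre fibration. The orbits of the centralizer $C$ of $J$ in $(G/K)^J$ are open, since $\mathfrak g^J\to(\mathfrak g/\mathrm{Ad}_g\mathfrak k)^J$ is onto. A homotopy $x_\tau$ of maps from a disk to $(G/K)^J$ can therefore be written $a_\tau x_0$, with $a_\tau$ valued in $C$ and $a_0=1$. Postcomposition with $(a_\tau,\mathrm{id}_N,(a_{t\tau})_t)$ lifts it.

Both sides of the asserted equivalence preserve colimits in $A$. So assume that $A$ is corepresented by $(K,M)$. For an $H$-space $Q$ over $G/K$, define a functor on $\mathcal M_H$ by
$$A_Q(J,N)=Q^J\times_{(G/K)^J}\mathcal M_G((K,M),(J,N)).$$
Define a based $H$-space $Y_Q$ by pulling back the bundle $G\times_KM^+\to G/K$ to $Q$ and collapsing the section at infinity. The formula
$$(q,[g,e,\lambda])\longmapsto\big(y\mapsto(q,[g,e^{-1}y])\big)$$
gives a map $A_Q\to\Gamma Y_Q$, with adjoint $\beta_Q:\mathsf BA_Q\to Y_Q$. The map in the lemma is $\beta_{G/K}$.

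Both pullbacks are homotopy pullbacks, so the source and target of $\beta_Q$ preserve colimits in $Q$. It thus suffices to treat an orbit $Q=H/L$, mapping to $G/K$ by $L\mapsto gK$.

Let ${}^gM$ be $M$ with $l\in L$ acting as $g^{-1}lg$, and with its framing multiplied by $g$. Precomposition with $(g,\mathrm{id},g):M\to{}^gM$ identifies $\mathcal M_H((L,{}^gM),-)$ with $A_Q$. Also $Y_Q=H_+\wedge_L({}^gM)^+$. Under these identifications $\beta_Q$ is the identity. ∎

## 4. Nonabelian Poincaré duality

For finite groups, equivariant nonabelian Poincaré duality is proved in [HHKWZ] and [Zo]. A closely related statement for stratified spaces is in [AFT]. We give a direct proof for compact Lie groups. The handle induction follows [AF] and [Ho].

**Theorem 4.1.** *Let $M$ be a framed $H$-manifold and $X$ a based $H$-space. Suppose $X^K$ is $(\dim V^K)$-connective whenever $M^K\ne\emptyset$. Then*
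$$\int_M(\Gamma X)^H\longrightarrow\mathrm{Map}^H_*(M^+,X)$$
*is an equivalence.*

*Proof.* Write $T=(\Gamma X)^H$, and call $M$ *good* if the conclusion holds. Tubes are good. By Lemma 3.2, finite disjoint unions of good manifolds are good. The hypothesis passes to invariant open subsets.

Write $M=\xi|_{\operatorname{int}N}$ for a smooth $H$-vector bundle $\xi$ over a compact $H$-manifold $N$ with boundary. This is always possible with $\xi$ of rank zero. We induct on $\dim N$, and then on the number of handles in (F2). The case $N=\emptyset$ is clear.

*Cutting.* Let $N$ be obtained from $N'$ by attaching a handle along $\Sigma=H\times_K(S(W_1)\times D(W_2))$. Choose an invariant bicollar $\Sigma\times[-1,1]\subset N$. For $s\in(-1,1)$, let $\Sigma_s\subset M$ be the total space of $\xi$ over $\operatorname{int}\Sigma\times\{s\}$. These are disjoint closed invariant hypersurfaces.

For finite nonempty $I\subset(-1,1)$, put $M_I=M\setminus\bigcup_{s\in I}\Sigma_s$. It is the disjoint union of:

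- a vector bundle over $\operatorname{int}N'$;
- a vector bundle over the open handle, which is a tube;
- $|I|-1$ vector bundles over $\operatorname{int}\Sigma\times\mathbb R$.

Each piece of the last kind is diffeomorphic to a vector bundle over $H\times_KS(W_1)$, which is empty or has smaller dimension than $N$. By induction, every $M_I$ is good.

It remains to show that each side of the theorem at $M$ is the colimit of its values at the $M_I$, with the sets $I$ ordered by reverse inclusion.

*The left side.* Fix a tube system $D$ and use the notation of Lemma 3.1. An orbit meets at most one $\Sigma_s$. Hence the open sets $E(M_{\{s\}})$ cover $E(M)$, and their finite intersections are the $E(M_I)$. Descent for open covers [HA, Theorem A.3.1] and Lemma 3.1 give
$$\operatorname*{colim}_I\mathrm{Emb}^H(D,M_I)\simeq\mathrm{Emb}^H(D,M).$$
Taking the coend with $T$ gives $\operatorname{colim}_I\int_{M_I}T\simeq\int_MT$.

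*The right side.* The cofibre sequences $\bigvee_{s\in I}\Sigma_s^+\to M^+\to M_I^+$ show that the fibre of $T(M_I)\to T(M)$ over $f$ is $\prod_{s\in I}F_s$, naturally in $I$. Here $F_s$ is the space of equivariant nullhomotopies of $f|_{\Sigma_s^+}$.

If $\Sigma_s^J$ is nonempty, it has dimension $\dim V^J-1$. So $F_s$ is nonempty by Lemma 3.3.

Colimits of spaces commute with pullback. The fibre of $\operatorname{colim}_IT(M_I)\to T(M)$ over $f$ is therefore $\operatorname{colim}_I\prod_{s\in I}F_s$, which is the join of all the $F_s$. A join of $k$ nonempty spaces is $(k-2)$-connected, so this infinite join is contractible. ∎

Thus $\Gamma X$ is a grouplike algebra whenever $X$ is $V$-connective.

## 5. Adding the top orbit type

Write $V=\mathbb R^n\oplus V'$ with $(V')^G=0$. Fix a based $G$-space $Z$ such that $Z^K$ is $(\dim V^K)$-connective for all **proper** subgroups $K$.

In this section we work in $\mathrm{Man}^G$. We omit the superscript $G$ from $\mathcal T$, $\mathrm{Emb}$ and $\Gamma X$, and put $R=\Gamma Z$. Let $\mathcal T'\subset\mathcal T$ consist of the tube systems without fixed points. Define two $\infty$-categories.

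- $\mathcal X_Z$ consists of the based $G$-maps $X\to Z$ that are equivalences on $K$-fixed points for all proper $K$. By Lemma 3.4, $X\mapsto X^G$ identifies it with $(\mathcal S_*)_{/Z^G}$.
- $\mathcal A_Z$ consists of the maps $T\to R|_{\mathcal T}$ of multiplicative functors on $\mathcal T$ that are equivalences on $\mathcal T'$.

If $M^G=\emptyset$, all cells of $M^+$ other than the basepoint have proper isotropy. Then $\Gamma X(M)\simeq R(M)$ for $X\in\mathcal X_Z$. Hence $\Gamma$ induces a functor $\mathcal X_Z\to\mathcal A_Z$.

**Proposition 5.1.** *This functor has a left adjoint $L$, with the following properties.*

- *(a) The space $(LT)^G$ is $n$-connective for every $T$.*
- *(b) The unit $T\to\Gamma LT$ is an equivalence if $n=0$ or $T(V)$ is grouplike.*
- *(c) The counit $L\Gamma X\to X$ is an equivalence if $X^G$ is $n$-connective.*

*Proof.* **Step 1: free objects.** Evaluation at $V$ gives a conservative functor $\mathrm{ev}:\mathcal A_Z\to\mathcal S_{/R(V)}$. Geometric realizations in $\mathcal A_Z$ exist and are computed objectwise, because they commute with finite products. So $\mathrm{ev}$ preserves them.

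Its left adjoint $F$ is an operadic left Kan extension, which we spell out. Let $\mathcal I$ be the category of finite sets in which a morphism $I\to I'$ is a bijection from a subset of $I$ onto $I'$. Given $S\to R(V)$, let $FS$ be the left Kan extension of $(D',I)\mapsto R(D')\times S^I$ along
$$\mathcal T'\times\mathcal I\to\mathrm{Man}^G,\qquad(D',I)\mapsto D'\sqcup(I\times V).$$
By transitivity, $FS$ is left Kan extended from $\mathcal T$. The argument of Lemma 3.2 shows that it is multiplicative and that
$$FS(M)\simeq\coprod_{k\ge0}\Big(\big(\mathrm{Emb}(-\sqcup kV,M)\otimes R|_{\mathcal T'}\big)\times S^k\Big)_{h\Sigma_k}.\tag{1}$$
The coend is over the total morphisms of $\mathcal T'$.

A map from $FS$ to a multiplicative functor $T$ is a pair of maps $R|_{\mathcal T'}\to T|_{\mathcal T'}$ and $S\to T(V)$. In particular there is a canonical map $FS\to R$.

If $M^G=\emptyset$, only $k=0$ contributes to (1), and Theorem 4.1 gives
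$$FS(M)\simeq\int_MR\simeq R(M).\tag{2}$$
So $FS|_{\mathcal T}$ lies in $\mathcal A_Z$, and $F$ is left adjoint to $\mathrm{ev}$. By (F4), every object of $\mathcal A_Z$ is a geometric realization of objects $FS$.

**Step 2: computing $FS(V)$.** Put $P=\{v\in V':|v|>1\}$ and $V_{\rm out}=\mathbb R^n\times P$. Let $\kappa:P\sqcup V'\to V'$ be the inclusion on $P$ and $v\mapsto v/\sqrt{1+|v|^2}$ on $V'$, framed by the shrinking isotopy. For multiplicative $T$ on $\mathrm{Man}^G$, it induces a natural map of $E_n$-algebras
$$\mu:T(V_{\rm out})\times T(V)\to T(V).$$
Let $j:C_nS\to FS(V)$ be the $E_n$-map extending $S\to FS(V)$. We claim that
$$\mu\circ(1\times j):FS(V_{\rm out})\times C_nS\longrightarrow FS(V)\tag{3}$$
is an equivalence.

By (1), this map is induced by the maps
$$\mathrm{Emb}(D',V_{\rm out})\times E_n(k)\to\mathrm{Emb}(D'\sqcup kV,V),\qquad(a,b)\mapsto(1\times\kappa)\circ\big(a\sqcup(b\times1)\big),$$
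for $D'\in\mathcal T'$. It suffices to show that these are equivalences.

Equivariant embeddings preserve isotropy groups. So $D'$ must land in $V\setminus V^G$, while the cores of $kV$ land in $V^G$. By Lemma 3.1, the target is therefore equivalent to
$$\mathrm{Emb}(D',V\setminus V^G)\times\mathrm{Emb}(kV,V),$$
and our map becomes a product of two maps.

The first is an equivalence, because the isotopy $v\mapsto v+\tau v/|v|$ in the $V'$ coordinate moves $V\setminus V^G$ into $V_{\rm out}$ and preserves $V_{\rm out}$. The second is an equivalence, because both its source and target are compatibly equivalent to $\mathrm{Conf}_k(\mathbb R^n)$ by Lemma 3.1. This proves the claim.

**Step 3: the left adjoint.** The sphere $S^V$ is obtained from $S^n$ by attaching cells with proper isotropy. Hence, for $X\in\mathcal X_Z$,
$$\Gamma X(V)\simeq R(V)\times_{\Omega^nZ^G}\Omega^nX^G.\tag{4}$$
It follows that $\mathrm{Map}_{\mathcal A_Z}(FS,\Gamma-)$ is corepresented by the object $X_S$ with $X_S^G=\Sigma^nS_+$. Its map to $Z^G$ is adjoint to $S\to R(V)\to\Omega^nZ^G$.

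Every object of $\mathcal A_Z$ is a realization of free ones. So $L$ exists, $LFS=X_S$, and (a) holds.

By (4) and (F3), $\Gamma$ preserves geometric realizations of objects whose $G$-fixed points are $n$-connective.

**Step 4: the unit on free objects.** Put $X=X_S$. The unit extends to a map $\eta:FS\to\Gamma X$ on $\mathrm{Man}^G$. By (2) it is an equivalence at $V_{\rm out}$.

The sphere $S^{V'}$ is the mapping cone of $S(V')_+\to S^0$. So there is a fibre sequence
$$\Gamma X(V)\xrightarrow{\ \rho\ }\Omega^nX^G\longrightarrow Q,\qquad Q=\mathrm{Map}^G_*(S^n\wedge S(V')_+,X).\tag{5}$$
The collapse map of $\kappa$ is the standard coaction $S^{V'}\to\Sigma S(V')_+\vee S^{V'}$. Thus $\Gamma X(V_{\rm out})=\Omega Q$, and $\mu$ is the principal action of $\Omega Q$ on the fibres of $\rho$.

The space $\Gamma X(V)=\Omega^n\mathrm{Map}^G_*(S^{V'},X)$ is an $n$-fold loop space. So $S\to FS(V)\to\Gamma X(V)$ extends to an $n$-fold loop map $\sigma:\Omega^n\Sigma^nS_+\to\Gamma X(V)$. By the construction of $X_S$, $\rho\sigma\simeq\mathrm{id}$. By freeness of $C_nS$, $\eta j\simeq\sigma\alpha$. We obtain a commutative square of $E_n$-algebras:
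$$\begin{array}{ccc}
FS(V_{\rm out})\times C_nS&\xrightarrow{\ \mu(1\times j)\ }&FS(V)\\
{\scriptstyle\eta\times\alpha}\big\downarrow&&\big\downarrow{\scriptstyle\eta}\\
\Gamma X(V_{\rm out})\times\Omega^n\Sigma^nS_+&\xrightarrow{\ \mu(1\times\sigma)\ }&\Gamma X(V).
\end{array}$$
The top map is the equivalence (3). The bottom map is an equivalence because a section trivializes a principal fibration.

By (F3), $\eta(V)$ is an equivalence if $n=0$. If $n\ge1$, it induces an equivalence on classifying spaces, since these preserve finite products.

**Step 5: conclusion.** Write $T$ as a realization of free objects. By Step 3, the unit of $T$ is the realization of their units. Classifying spaces commute with realizations. So $T(V)\to\Gamma LT(V)$ is an equivalence if $n=0$, and an equivalence on classifying spaces if $n\ge1$. In the latter case the target is grouplike, so the map is an equivalence when $T(V)$ is grouplike. Since $\mathrm{ev}$ is conservative, (b) follows.

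For (c), part (b) and the triangle identity show that $\Gamma$ sends the counit to an equivalence. Apply (5) with $Z$ in place of $X$. Its base $Q$ is connected, by Lemma 3.3 for $W=\mathbb R^n\times S(V')$. So $R(V)\to\Omega^nZ^G$ is surjective on components, and pullback along it detects equivalences.

By (4), $\Omega^n(L\Gamma X)^G\to\Omega^nX^G$ is then an equivalence. Both $(L\Gamma X)^G$ and $X^G$ are $n$-connective, so the counit is an equivalence. ∎

## 6. The recognition principles

### Proof of Theorem A

**Connectivity.** Let $A$ be an algebra. We show that $\mathsf BA$ is $V$-connective. By Lemma 3.5, it suffices to show that $(\mathsf BA)^G$ is $n$-connective, where $n=\dim V^G$. Assume $n\ge1$.

Let $Y$ be an $(n-1)$-truncated based space. Let $\tilde Y$ be the based $G$-space with $\tilde Y^G=Y$ and all other fixed point spaces contractible. Lemma 3.4 and (A2) give
$$\mathrm{Map}_*((\mathsf BA)^G,Y)\simeq\mathrm{Map}(A,\Gamma\tilde Y)\simeq\mathrm{Map}\big(A^G|_{\mathcal T^G},(\Gamma\tilde Y)^G|_{\mathcal T^G}\big).$$
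On a tube system, $(\Gamma\tilde Y)^G$ is a finite power of $\Omega^nY\simeq *$. So the mapping space is contractible for all such $Y$, as required.

Together with Theorem 4.1, this shows that $\mathsf B\dashv\Gamma$ restricts to the stated adjunction.

We prove the claims about the counit and unit by induction on $(\dim G,|\pi_0G|)$, ordered lexicographically. Assume them for all proper subgroups.

**The counit.** Let $X$ be $V$-connective, and apply §5 with $Z=X$. By Lemma 3.5 and induction, $\varepsilon:\mathsf B\Gamma X\to X$ is an object of $\mathcal X_X$. For $Y\in\mathcal X_X$, consider
$$\mathrm{Map}_{/X}(X,Y)\xrightarrow{\varepsilon^*}\mathrm{Map}_{/X}(\mathsf B\Gamma X,Y)\simeq\mathrm{Map}_{/\Gamma X}(\Gamma X,\Gamma Y)\longrightarrow\mathrm{Map}_{\mathcal A_X}(\Gamma X,\Gamma Y).$$
The last arrow is restriction to $\mathcal T^G$. The map $\Gamma Y\to\Gamma X$ is an equivalence outside $\mathrm{Man}^G$, and $\Gamma X$ satisfies (A2). So the last arrow is an equivalence, by Lemmas 3.4 and 3.2.

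The composite is the map induced by $\Gamma$, and is an equivalence by Proposition 5.1(c). Thus $\varepsilon^*$ is an equivalence for all $Y$. By the Yoneda lemma in $\mathcal X_X$, $\varepsilon$ is an equivalence.

**The unit.** If the unit of $A$ is an equivalence, then $A$ is grouplike.

Conversely, let $A$ be grouplike and put $Z=\mathsf BA$. By Lemma 3.5 and induction, $A\to\Gamma Z$ is an equivalence at every $(H,M)$ with $H\ne G$. Both functors satisfy (A1) and (A3). So the map is also an equivalence on $G$-tube systems without fixed points. That is, $T=A^G|_{\mathcal T^G}$ is an object of $\mathcal A_Z$.

By Proposition 5.1(a) and (b), $X=LT$ is $V$-connective and $T\simeq(\Gamma X)^G|_{\mathcal T^G}$ over $(\Gamma Z)^G$. Both $A$ and $\Gamma X$ satisfy (A2), so this equivalence extends to $\mathrm{Man}^G$. Both map to $\Gamma Z$ by equivalences outside $\mathrm{Man}^G$. Lemma 3.4 now gives $A\simeq\Gamma X$.

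The counit of $X$ is an equivalence. By the triangle identity, so is the unit of $\Gamma X$, and hence that of $A$. This completes the induction.

**The consequences.** Statement 1 is now formal.

For statement 2, let $X$ be any based $G$-space. Let $X'\to X$ be its coreflection into the subcategory generated under colimits by the $G/H_+\wedge S^V$. Then $X'$ is $V$-connective and $\Omega^VX'\simeq\Omega^VX$. So $\Omega^VX$ underlies the grouplike algebra $\Gamma X'$. The converse follows from statement 1.

Statement 3 holds because $\Sigma^VY$ is $V$-connective and $\Sigma^V$ is left adjoint to $\Omega^V$. ∎

### Proof of Theorem B

Choose a cofinal sequence $0=V_0\subset V_1\subset\cdots$ of finite-dimensional subrepresentations of $U$, with $V_{i+1}=V_i\oplus W_i$. The assignments
$$M\mapsto M\times W_i,\qquad(g,e,\lambda)\mapsto(g,e\times g,\lambda\oplus g)$$
define a functor from the category $\mathcal M_G$ for $V_i$ to that for $V_{i+1}$.

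A *little $U$-tubes algebra* is a sequence of little $V_i$-tubes algebras $A_i$, with equivalences $A_i\simeq A_{i+1}(-\times W_i)$. All the $A_i$ have the same underlying $G$-space. The algebra is *grouplike* if every $A_i$ is.

There is a natural identification $c(H,M\times W_i)\cong c(H,M)\wedge S^{W_i}$. It gives
$$(\Gamma X)(-\times W_i)\simeq\Gamma(\Omega^{W_i}X).$$

Next, $\Omega^W$ sends $(V\oplus W)$-connective spaces to $V$-connective spaces. This is Lemma 3.3 applied to the $H$-manifolds $W\times\mathbb R^k$ with $k<\dim V^H$.

Taking the limit of Theorem A over $i$ therefore identifies grouplike little $U$-tubes algebras with the $\Omega$-$G$-spectra $E$ such that each $E(V_i)$ is $V_i$-connective. It remains to see that these are the connective spectra.

Let $E$ be such a spectrum and $k>0$. Choose $i$ with $V_i=\mathbb R^k\oplus W$. Then $\pi^H_{-k}E=\pi_0(\Omega^WE(V_i))^H=0$.

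Conversely, let $E$ be connective. Smashing with a based $H$-complex preserves connective $H$-spectra. So $S^V\wedge E$ is the $(\dim V^H)$-fold suspension of a connective $H$-spectrum. Hence $\pi_j(E(V)^H)=\pi_j^H(S^V\wedge E)=0$ for $j<\dim V^H$.

Finally, the underlying $G$-space corresponds to $\Omega^\infty$. Its left adjoint is $\Sigma^\infty$, which gives the statement about free algebras. ∎

## 7. Proof of Theorem C

**Part 1.** Let $G$ be finite. Every $H$-tube system is isomorphic to $I\times V$ for a finite $H$-set $I$. In particular, tube systems are closed under restriction to subgroups.

The full subcategory $\mathcal D\subset\mathcal M_G$ on the pairs $(H,I\times V)$ is the total category of operators of the $G$-operad $E_V$ of framed disks [Ho]. By [St, Theorem B], an $E_V$-algebra in $G$-spaces is a functor $A:\mathcal D\to\mathcal S$ whose Segal maps
$$A^H(I\times V)\longrightarrow\prod_{Hi\in I/H}A^{H_i}(V)$$
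are equivalences.

A morphism $(K,D)\to(H,M)$ over the coset $gK$ factors universally as $(K,D)\to(H,{}^gD)$ followed by a morphism of $\mathrm{Man}^H$. So the comma category of $\mathcal T^H$ over $M$ is reflective, hence cofinal, in that of $\mathcal D$ over $(H,M)$. By Lemma 3.2, (A2) therefore says exactly that $A$ is left Kan extended from $\mathcal D$. Given (A2), it suffices to check (A1) on $\mathcal D$.

The Segal condition implies (A1) on $\mathcal D$. Assuming (A1), we show by induction on $H$ that it is equivalent to (A3). We need only consider $I=H/K$ with $K\ne H$.

The Segal maps are the fixed point maps of an $H$-map
$$\theta:A(I\times V)\to\mathrm{Map}(I,A(V)).$$
By induction, $\theta$ is an equivalence at proper subgroups. Since $E\mathcal P\times I\simeq I$, the target $Y$ of $\theta$ satisfies $Y^H\simeq\mathrm{Map}^H(E\mathcal P,Y)$. Thus $\theta^H$ is an equivalence if and only if (A3) holds for $I\times V$. Restriction to $\mathcal D$ is the required equivalence.

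**Part 2.** Let $H$ be the identity component of $G$. Let $K\subsetneq H$ be a principal isotropy group of the $H$-action on $V$. Put $X=S^2\wedge(G/K)_+$, so that $X^H=*$.

A point of $\mathbf CX$ other than the basepoint has a nonempty finite set of labels in $X\setminus *$. If the point is $H$-fixed, this set is $H$-invariant. It is then pointwise fixed, since $H$ is connected. So $(\mathbf CX)^H=*$.

On the other hand, $(\Omega^V\Sigma^VX)^H$ has the retract $\mathrm{Map}^H_*(S^V,Y)$, where $Y=S^V\wedge S^2\wedge(H/K)_+$. We show that this retract is not contractible.

If $J$ is a non-principal isotropy group, then $Y^J=*$. So every $H$-map $S^V\to Y$ factors through the one-point compactification of the principal stratum. This is a based complex with cells $H/K\times D^j$, $j\le m$, where $m$ is the dimension of the manifold $B$ of principal orbits.

We have $Y^K=S^r\wedge(N_HK/K)_+$, with $r=\dim V^K+2\ge m+2$. By obstruction theory, $\pi_{r-m}\mathrm{Map}^H_*(S^V,Y)$ is the degree $m$ Bredon cohomology of this complex, with coefficients in
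$$\pi_rY^K=\mathbb Z[\pi_0(N_HK/K)].$$
The mod $2$ augmentation maps these coefficients equivariantly onto $\mathbb Z/2$. Top-degree cohomology is right exact, so the group surjects onto $H^m_c(B;\mathbb Z/2)\neq0$. ∎
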